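# Localization for Landau and Dirac Hamiltonians with Bernoulli and Poisson impurities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Anderson localization and strong dynamical localization for the Landau Hamiltonian with Poisson impurities, and with alloy impurities having any bounded nondegenerate distribution, including Bernoulli. We also prove band-edge localization for Dirac operators with such distributions. The main step is a Wegner estimate with stretched-exponential probability. It removes the restriction on the unique continuation exponent in the Bourgain–Kenig method.

## 1. Introduction

### Previous results

Localization for the random Landau Hamiltonian underlies the theory of the integer quantum Hall effect. It is known when the impurities carry coupling constants with a regular distribution [CH, W, GKS, GKM]. For gapped Dirac operators, Barbaroux, Cornean and Zalczer [BCZ] proved band-edge localization for couplings with a bounded density that decays at the ends of its support.

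For $-\Delta+V$, singular randomness was treated by Bourgain and Kenig [BK] (Bernoulli), Germinet, Hislop and Klein [GHK] (Poisson), and Germinet and Klein [GK] (general distributions). The lattice Bernoulli problem near the spectral edge was solved for $d=2$ in [DS], for $d=3$ in [LZ], and recently in every dimension in [LLZ].

The continuum method needs a unique continuation bound $e^{-R^\gamma}$ with $\gamma<(1+\sqrt3)/2$. The same threshold appears in [LLZ]. With a constant magnetic field the available exponent is $2$. For this reason, the introduction of [GK] lists Landau Hamiltonians with singular randomness as an open problem. To my knowledge it has remained open, as has the corresponding problem for continuum Dirac operators in $d\ge2$.

### Results

Write $|x|$ for the sup norm, $\Lambda_r(x)=\{y:|y-x|<r\}$, $\Lambda_r=\Lambda_r(0)$, and $\chi_x=1_{\Lambda_1(x)}$. We say that $H$ is **localized in $I$** if it almost surely has pure point spectrum in $I$ with exponentially decaying eigenfunctions, and if for some $C,\zeta>0$
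$$
\mathbb E\sup_{|f|\le1}\|\chi_xf(H)1_I(H)\chi_y\|\le Ce^{-|x-y|^\zeta},\qquad x,y\in\mathbb Z^d. \tag{1}
$$

Let $H_B$ be the Landau Hamiltonian on $L^2(\mathbb R^2)$ with field $B>0$, so that $\sigma(H_B)=\{B,3B,\dots\}$. Throughout, $u\ge0$ is bounded, compactly supported, and bounded below by a positive constant near the origin.

**Theorem 1 (Landau Hamiltonians).** Fix $B$, $u$ and $E_*>0$.

(a) Let $H=H_B+\lambda\sum_\xi u(\cdot-\xi)$, where $\xi$ runs over a Poisson process of fixed positive density. For all sufficiently small $|\lambda|>0$, $H$ is localized in
$$I=\{|E|\le E_*:\ \operatorname{dist}(E,\sigma(H_B))\ge|\lambda|\log(1/|\lambda|)\}.$$
Almost surely, $I\cap(B,\infty)\subset\sigma(H)$.

(b) Let $H=H_B+\sum_{i\in\mathbb Z^2}\omega_iu(x/a-i)$, where the $\omega_i$ are i.i.d., bounded and not constant. Put $\bar v=\mathbb E\omega_0\int u$ and fix $\delta>0$. For all sufficiently small lattice spacings $a>0$, $H$ is localized in
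$$I=\{|E|\le E_*:\ \operatorname{dist}(E-\bar v,\sigma(H_B))\ge\delta\}.$$

In (b) the disorder strength is arbitrary. If $[\omega_-,\omega_+]$ is the convex hull of the support of $\omega_0$, the spectrum becomes dense in $\sigma(H_B)+[\omega_-,\omega_+]\int u$ as $a\to0$. So the statement is not vacuous.

From now on $d\ge2$, and $H_0$ is one of the following operators.

- **(S)** $(-i\nabla-\mathcal A)^2$ on $L^2(\mathbb R^d)$, where $\mathcal A$ is a real linear vector field, possibly zero.
- **(D)** $D=\alpha\cdot(-i\nabla)$ on $L^2(\mathbb R^d;\mathbb C^\nu)$, where the $\alpha_j$ are Hermitian and $\alpha_j\alpha_k+\alpha_k\alpha_j=2\delta_{jk}$.

Potentials are Hermitian matrix valued. The potential $V_{\rm per}$ is bounded and $\mathbb Z^d$-periodic, and may include a mass term.

**Theorem 2 (band edges).** Let $H=H_0+V_{\rm per}+\sum_it_iu(\cdot-i)$, where the $t_i\in[0,1]$ are i.i.d. with $0$ and $1$ in their support. Put $U=\sum_iu(\cdot-i)$ and $H_{[s]}=H_0+V_{\rm per}+sU$. Suppose that $E_0\in\sigma(H_{[1]})$ and that, for some $g>0$, the interval $(E_0,E_0+g)$ misses $\sigma(H_{[s]})$ for all $s\in[0,1]$. Then $H$ is localized in a neighbourhood of the band edge $E_0$ in each of these cases.

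(i) The magnetic fluxes through the faces of the unit cell, if any, lie in $2\pi\mathbb Q$, and $E_0$ is not an eigenvalue of $H_{[1]}$. The law of $t_0$ is arbitrary.

(ii) The $t_i$ are Bernoulli and $\mathbb P(t_0=1)>0$ is sufficiently small. The flux is arbitrary.

The same holds at lower edges, with $H_{[0]}$ and $1-t_i$ in place of $H_{[1]}$ and $t_i$.

The eigenvalue condition in (i) always holds for two-dimensional Dirac operators with $\nu=2$ [Da]. So for $u$ as above, the graphene antidot lattices of [BCZ] are covered with no regularity or decay assumption on the couplings. The condition also always holds for $-\Delta+V$ [T]. Even there, (1) improves on [GK], which bounds only small fractional powers of the transport moments in expectation.

I make no claim about the centres of the Landau bands, or about band edges outside (i) and (ii).

### The general criterion

Consider
$$H=H_0+V,\qquad V=V_{\rm per}+\sum_{i\in\mathbb Z^d}(w_i+t_iu_i)(\cdot-i).$$
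The pairs $(w_i,u_i)$ are i.i.d. random potentials supported in $\Lambda_{r_0}$, with $u_i\ge0$ and
$$\mathbb P(\|w_0\|_\infty+\|u_0\|_\infty>s)\le C_0e^{-s}.$$
The $t_i\in[0,1]$ are i.i.d. and independent of the pairs. Almost surely $V$ grows at most logarithmically, so $H$ is essentially self-adjoint on $C_c^\infty$. Fix $\delta_0\in(0,1/2)$, and write $\mathsf B(x,r)$ for Euclidean balls.

A cube $\Lambda$ is **$(E,\eta)$-nonresonant** if $\|(H-E)\psi\|\ge\eta\|\psi\|$ for all $\psi\in C_c^\infty(\Lambda)$. Subcubes inherit this property.

Put $b=14(5d+50)$, fix an integer $k_0$ with $2^{k_0-1}\ge b$, and set $A=2^{k_0+2}$.

**Theorem 3.** There is $N_*$, depending only on $d,\nu,\delta_0$ and on upper bounds for $r_0,C_0,E_*,\|\nabla\mathcal A\|,\|V_{\rm per}\|_\infty$, with the following property. Let $I\subset[-E_*,E_*]$ be compact and let $N\ge N_*$ be an integer. Assume:

- **(H1)** $\mathbb P\big(u_0\ge1/N\text{ on }\mathsf B(0,\delta_0)\big)\ge2/N$, and $\sup_s\mathbb P(s\le t_0\le s+1/N)\le1-1/N$.
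- **(H2)** With probability at least $1-N^{-dA^2}$, the cube $\Lambda_{N^A}$ is $(E,N^{-1/10})$-nonresonant for every $E\in I$ and every value of $t_0$ in $[0,1]$.

Then $H$ is localized in $I$.

### Method

One step of the proof resembles the mechanism of [BCZ]. In a spectral gap, a Birman–Schwinger identity ties each resonant state to the perturbation. Feynman–Hellmann monotonicity then moves its energy, with no need for semiboundedness or a covering condition.

We argue similarly at every scale, with the random operator itself as the background. An auxiliary perturbation opens a small gap at $E$, and the resonance problem becomes a finite matrix $M(t)$ that is monotone in the couplings. We reveal the couplings shell by shell, and each shell removes one resonant direction with a definite probability. This replaces Sperner's lemma. The resulting probability bound is strong enough to absorb any polynomial unique continuation exponent.

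Free sites come from [BK], Poisson thinning from [GHK], and the two-cube induction from [DK]. Successive exposure of the randomness appears for lattice models in [Im, LSZ, LLZ].

## 2. Local estimates

Write $\|\psi\|_{x,r}=\|\psi\|_{L^2(\Lambda_r(x))}$. Functions are locally $H^2$ in case (S) and locally $H^1$ in case (D). Inequalities stated for smooth functions extend to these by density. Magnetic translations show that the probabilities below do not depend on the lattice point at which an event is centred.

In case (S), integration by parts gives the interior estimate
$$\|(-i\nabla-\mathcal A)\psi\|_{L^2(\Omega)}\le C_r\big(\|H_0\psi\|_{L^2(\Omega_r)}+\|\psi\|_{L^2(\Omega_r)}\big),$$
where $\Omega_r$ is the $r$-neighbourhood of $\Omega$. Hence in both cases, if $\theta$ has bounded first and second derivatives and $\Omega=\operatorname{supp}\nabla\theta$, then
$$
\|[H_0,\theta]\psi\|\le C\big(\|H_0\psi\|_{L^2(\Omega_1)}+\|\psi\|_{L^2(\Omega_1)}\big). \tag{2}
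$$

Let $H_{0,\Lambda}$ be the realization on a cube with Dirichlet conditions in case (S) and periodic conditions in case (D). For $r,K\ge1$,
$$
\operatorname{tr}1_{[-K,K]}(H_{0,\Lambda_r(x)})\le C(rK)^d. \tag{3}
$$
This follows from the diamagnetic heat kernel bound in case (S), and from Fourier series in case (D).

**Lemma 4 (unique continuation).** Let $\rho$ be sufficiently large, and suppose $|V|+|E|\le\rho$ on $\Lambda_{\rho^2}(x)$. If $0<\beta\le\gamma$ and
$$\|\psi\|_{x,\rho^2}\le\gamma,\qquad\|\psi\|_{L^2(\mathsf B(x,\delta_0))}+\|(H-E)\psi\|_{x,\rho^2}\le\beta,$$
then $\|\psi\|_{x,\rho}\le e^{\rho^5}\beta^{1/\rho}\gamma^{1-1/\rho}$.

*Proof.* Translate the centre to $0$, and let $r$ be the Euclidean radius. We first prove a Carleman estimate of the standard log-convex type (compare [J]). For $\varpi=r^{-\tau}e^{\kappa r^2}$ with $\kappa>0$, and for $F\in H^1$ compactly supported away from $0$,
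$$
2\sqrt\kappa\,\|\varpi F\|\le\|\varpi DF\|. \tag{4}
$$
Put $r=e^s$. Then $(\alpha\cdot x)(\alpha\cdot\nabla)=\partial_s+\mathcal L$, where $\mathcal L=\sum_{j<k}\alpha_j\alpha_k(x_j\partial_k-x_k\partial_j)$ is symmetric on the sphere. Let $\phi=(d/2-1-\tau)s+\kappa e^{2s}$ and $v=e^\phi F$. Integrating over $\mathbb R\times S^{d-1}$ gives
$$\|\varpi DF\|^2=\int|(\partial_s+\mathcal L-\phi')v|^2=\int\big(|\partial_sv|^2+|(\mathcal L-\phi')v|^2+\phi''|v|^2\big)\ge4\kappa\|\varpi F\|^2.$$

Now put $f=(H-E)\psi$ and $\rho'=\sqrt d\,\rho$. In case (D), take $F=\psi$. In case (S), choose matrices $\alpha_j$ as in (D) and a unit spinor $e$, and take
$$F=\big(\psi e,\ \alpha\cdot(-i\nabla-\mathcal A)\psi e\big).$$
The square of $\alpha\cdot(-i\nabla-\mathcal A)$ is $H_0$ plus a constant matrix. So in both cases $|DF|\le C_1\rho|F|+|f|$ on $\mathsf B(0,3\rho')$. By the interior estimate, $F$ has norm at most $C\rho\beta$ on $\mathsf B(0,\delta_0/2)$ and at most $C\rho\gamma$ on $\mathsf B(0,3\rho')$.

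Take a cutoff $\theta$ equal to $1$ for $\delta_0/2\le r\le2\rho'$ and supported in $\delta_0/4<r<3\rho'$. Apply (4) to $\theta F$ with $\sqrt\kappa=C_1\rho$, and absorb the term $C_1\rho|F|$. For every $\tau\ge0$ this gives
$$\|\psi\|_{0,\rho}\le e^{C\rho^4}\big((4\rho'/\delta_0)^\tau\beta+2^{-\tau}\gamma\big).$$
Choose $\tau$ with $(8\rho'/\delta_0)^\tau=\gamma/\beta$, and use $\log2/\log(8\rho'/\delta_0)\ge1/\rho$. ∎

A point $y\in\mathbb Z^d$ is **$(\ell,m,E)$-regular** if, for all smooth $\psi$,
$$
\|\psi\|_{y,1}\le e^{-m\ell}\|\psi\|_{y,\ell}+e^{\sqrt\ell}\|(H-E)\psi\|_{y,\ell}. \tag{5}
$$
Otherwise it is **singular**. This depends only on the variables indexed by $\Lambda_{\ell+r_0}(y)$.

A site $x$ is **$(\ell,m,E)$-free** if every $y$ with $|y-x|\le2\ell$ is regular for every value of $t_x$ in $[0,1]$. Freeness does not depend on $t_x$.

## 3. The Wegner estimate

**Proposition 5.** Assume (H1) with $N$ large. Let $\ell\ge N$ be an integer, $m\ge\ell^{-1/4}/2$, and $|E|\le E_*$. Suppose that, for the parameters $(\ell,m,E)$,
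$$\mathbb P(0\text{ is singular})\le\ell^{-2dA},\qquad\mathbb P(0\text{ is not free})\le1/N.$$
Then $\Lambda_{\ell^A}$ is $(E,e^{-\ell^b})$-nonresonant with probability at least $1-e^{-3\ell}$.

In the proof, "poly" denotes a quantity bounded by $C\ell^C$. We write $u_x$ for $u_x(\cdot-x)$, and set
$$L=\ell^A,\qquad\rho=\ell^6,\qquad h=\rho^7,\qquad J=\ell^{5d+7}+1,\qquad R=\ell^{5d+50},$$
$$\Gamma=e^\ell,\qquad\varepsilon=e^{-\ell^{3/2}},\qquad\Theta=e^{R^{13}}.$$
Note that $(J+1)h\le R$ and $R^{14}=\ell^b$. For large $\ell$, $\varepsilon$ is smaller than any fixed power of $1/\Gamma$.

### Step 1. Conditioning

Call $x\in\ell^3\mathbb Z^d$ *usable* if it is free and $u_x\ge1/\ell$ on $\mathsf B(x,\delta_0)$. These events are independent, and each has probability at least $1/\ell$. Outside an event of probability $\mathrm{poly}\cdot e^{-\ell^2}$, the following hold.

1. For $i\in\Lambda_{4L}$, we have $\|w_i\|_\infty+\|u_i\|_\infty\le\ell^2$. Thus $|V|+|E|\le\ell^3$ on $\Lambda_{3L}$, for all values of the $t_i$.
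2. For every lattice point $z\in\Lambda_{3L}$, the cube $\Lambda_{\rho-1}(z)$ contains a usable site.
3. There are no $\ell^2$ singular points in $\Lambda_{3L}$ with mutual distances at least $3\ell$.

For item 2, each cube contains at least $\ell^3$ candidates. For item 3, independence bounds the failure probability by $((6L)^d\ell^{-2dA})^{\ell^2}$.

Condition on everything except the $t_x$ with $x\in\ell^3\mathbb Z^d$. This determines the usable sites. Then condition on $t_x$ at the unusable sites. The remaining variables are still i.i.d. Changing them within $[0,1]$ does not change the singular set: points within $2\ell$ of a usable site stay regular, and other points do not see these variables. So items 1–3 are now determined, and we assume they hold.

The singular points in $\Lambda_{3L}$, together with the origin, number at most $\ell^{d+3}$. Choose an integer $L'\in[2L,3L]$ such that all of them are at distance at least $2R^4$ from $\partial\Lambda_{L'}$. Let $Z$ be the set of those lying in $\Lambda=\Lambda_{L'}$. Define
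$$Y=\Lambda\setminus\Lambda_{L'-2\ell},\qquad r(x)=\operatorname{dist}(x,Z),$$
$$S_j=\{x\text{ usable}:jh\le r(x)\le R\}\quad(1\le j\le J),\qquad S=S_1.$$
Condition also on the couplings outside $S$. For $t\in[0,1]^S$, let $H(t)=H_{0,\Lambda}+V(t)$. Every lattice point of $\Lambda\setminus Z$ is regular for every $t$.

We record a consequence. Suppose $q\ge10\ell$, $\Lambda_q(y)\subset\Lambda\setminus(Y\cup Z)$, and $(H(t)-E')\psi=0$ on $\Lambda_q(y)$, with $|E'-E|\le e^{-\ell/4}$. Each use of (5) gains at least a factor $e^{-1}$ and moves the centre by at most $\ell$. Hence
$$
\|\psi\|_{y,1}\le e^{-q/(2\ell)}\max_{z\in\mathbb Z^d\cap\Lambda_q(y)}\|\psi\|_{z,1}. \tag{6}
$$

### Step 2. Opening a gap

For $z\in Z$, take a cutoff $\theta_z$ equal to $1$ on $\Lambda_1(z)$ and supported in $\Lambda_2(z)$. Let $P$ be the orthogonal projection onto
$$X=\sum_{z\in Z}\theta_z\operatorname{Ran}1_{[-\ell^4,\ell^4]}(H_{0,\Lambda_3(z)}).$$
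By (3), $n:=\dim X\le\ell^{5d+4}$. The operator $\Pi=P+1_Y$ is a projection. By the spectral theorem and (2),
$$\|\theta_z\psi\|\le\|\theta_zP\psi\|+C\ell^{-4}\big(\|H_0\psi\|_{z,3}+\|\psi\|_{z,3}\big).$$
Sum the squares over $z\in Z$, use $|V|+|E|\le\ell^3$, and apply (5) at the other lattice points needed to cover $\Lambda\setminus Y$. After absorbing small multiples of $\|\psi\|$, we get
$$
\|\psi\|\le C\|\Pi\psi\|+e^{\frac32\sqrt\ell}\|(H(t)-E)\psi\|,\qquad\psi\in\operatorname{Dom}H(t). \tag{7}
$$

Put $s_0=e^{-2\sqrt\ell}$, and consider the analytic eigenvalue branches of $H(0)+s\Pi$ for $s\in[s_0,2s_0]$. Their slopes lie in $[0,1]$. So a branch that comes within $s_0$ of $E$ stays within $2s_0$ of $E$. By (3) there are at most poly such branches. By (7) and the Feynman–Hellmann formula, each has slope at least a constant $c>0$. Since $\mathrm{poly}\cdot e^{-\ell/4}<s_0$, we can fix $s\in[s_0,2s_0]$ with
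$$\operatorname{dist}\big(E,\sigma(H(0)+s\Pi)\big)\ge2e^{-\ell/4}.$$

This gap persists for every $t$. Indeed, suppose $H(t)+s\Pi$ had a normalized eigenfunction $\psi$ with eigenvalue within $e^{-\ell/4}$ of $E$. Applying (6) near each site of $S$, with $q=\ell^3/2$, gives $\|(H(t)-H(0))\psi\|\le\mathrm{poly}\cdot e^{-\ell^2/4}$. This contradicts the choice of $s$. Therefore
$$G_t=(H(t)+s\Pi-E)^{-1}\quad\text{satisfies}\quad\|G_t\|\le e^{\ell/4}\quad\text{for all }t.$$

Define $\Psi_t=G_t|_X$ and the Hermitian matrix
$$M(t)=s^{-1}-PG_t|_X.$$
Let $\psi\in C_c^\infty(\Lambda_L)$ and $f=(H(t)-E)\psi$. Then $\psi=G_t(f+sP\psi)$, and so $M(t)\,sP\psi=PG_tf$. If $M(t)$ is invertible, it follows that
$$
\|\psi\|\le\Gamma\big(1+\|M(t)^{-1}\|\big)\|f\|. \tag{8}
$$
It remains to bound $\|M(t)^{-1}\|$.

### Step 3. Four matrix inequalities

Write $K[v]=\langle v,Kv\rangle$. On $X$, define
$$K_x(t)=\Psi_t^*u_x\Psi_t=\partial_{t_x}M(t),\qquad Q_j(t)=\sum_{x\in S_j}K_x(t)+\Theta^{-2}\varepsilon^j.$$
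Then $e^{-3R^{13}}\le Q_j(t)\le\Gamma$. The form $Q_j$ measures how much the couplings in $S_j$ can change $M$.

**Lemma 6.** Suppose $t$ and $t'$ agree outside $S_j$.

(a) $Q_j(t')\le\Gamma Q_j(t)$ and $\pm(M(t')-M(t))\le\Gamma Q_j(t)$.

(b) If $x\in S_j$, $t_x=0$ and $0\le\sigma\le1-t'_x$, then
$$M(t'+\sigma e_x)-M(t')\ge\sigma\Gamma^{-1}\big(\tfrac12K_x(t)-\varepsilon Q_j(t)\big).$$

(c) For $j<J$, $Q_{j+1}(t)\le2\varepsilon Q_j(t)$.

(d) For $j<J$, $\|v\|^2\le\Theta\big(\sum_{x\in S_j}K_x(t)[v]+\|M(t)v\|^2\big)$.

*Proof.* (a) With $\Delta=H(t')-H(t)$, the resolvent identity gives
$$
\Psi_{t'}-\Psi_t=-G_{t'}\Delta\Psi_t,\qquad M(t')-M(t)=\Psi_t^*\Delta\Psi_{t'}. \tag{9}
$$
The $u_x$ with $x\in S$ have disjoint supports, so $\|\Delta\Psi_tv\|^2\le\ell^2Q_j(t)[v]$. The first identity now gives the first claim. The second identity and Cauchy–Schwarz give the second claim.

(b) Let $\tilde t$ be $t'$ with its $x$-coordinate set to $0$. The argument of (a), for this single coordinate, gives $K_x(\tilde t)\le\Gamma K_x(t'+\sigma'e_x)$ for $0\le\sigma'\le\sigma$. Integrating in $\sigma'$,
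$$M(t'+\sigma e_x)-M(t')\ge\sigma\Gamma^{-1}K_x(\tilde t).$$
Put $\varphi=(\Psi_{\tilde t}-\Psi_t)v$. By (9), $\|\varphi\|^2\le\Gamma Q_j(t)[v]$, and $(H(\tilde t)-E)\varphi=0$ on $\Lambda_{\ell^3-r_0}(x)$. So (6) gives $\|u_x^{1/2}\varphi\|^2\le\varepsilon Q_j(t)[v]$. Hence $K_x(\tilde t)\ge\frac12K_x(t)-\varepsilon Q_j(t)$.

(c) Let $\|v\|=1$, $\psi=\Psi_tv$ and $\beta=Q_j(t)[v]^{1/2}$. In the shell $jh\le r\le(j+1)h$ we have $(H(t)-E)\psi=0$. For $x\in S_j$ we have $\|\psi\|_{L^2(\mathsf B(x,\delta_0))}\le\ell\beta$.

Fix a lattice point $y$ with $|r(y)-(j+\frac12)h|\le3$. For $0\le i\le\rho^2$, put
$$c_i=\max\big\{\log_+(\|\psi\|_{z,1}/\beta):\ z\in\mathbb Z^d,\ |z-y|\le h/4-2\rho^2i\big\}.$$
By item 2, for each such $z$ there is $x\in S_j$ with $\Lambda_1(z)\subset\Lambda_\rho(x)$. Apply Lemma 4 at these sites, with $\ell\beta$ and $\rho^{2d}e^{c_i}\beta$ in the roles of $\beta$ and $\gamma$. This gives
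$$c_{i+1}\le2\rho^5+(1-1/\rho)c_i.$$
Since $c_0\le R^{14}$, we obtain $c_{\rho^2}\le2\rho^6+e^{-\rho}R^{14}\le3\rho^6$. Now (6), with $q=h/8$, yields
$$\|\psi\|_{y,1}\le e^{3\rho^6-h/(16\ell)}\beta\le e^{-\rho}\beta.$$

Let $\theta$ be the indicator of $\{r>(j+\frac12)h\}$, mollified at scale $1$. It vanishes near $Z$ and equals $1$ near $Y$. Hence $(H(t)+s\Pi-E)\theta\psi=[H_0,\theta]\psi$. By (2) and the bound on $G_t$,
$$\|\theta\psi\|\le\Gamma e^{-\rho}\beta.$$
Thus $\sum_{x\in S_{j+1}}K_x(t)[v]\le\varepsilon\beta^2$. Also $\Theta^{-2}\varepsilon^{j+1}\le\varepsilon\beta^2$. This proves (c).

(d) Suppose the claim fails for a unit vector $v$, and put $\psi=\Psi_tv$. Then
$$(H(t)-E)\psi=sM(t)v\quad\text{off }Y,\qquad P\psi=s^{-1}v-M(t)v.$$
The second identity gives $\|P\psi\|\ge1$. So $\|\psi\|_{z,2}\ge1/R$ for some $z\in Z$.

Walk from $z$ along a coordinate direction. The function $r$ changes by at most $1$ per step, and is below $R$ at no more than $2R|Z|$ points. So within $2R|Z|$ steps it takes the value $\lfloor(j+\frac12)h\rfloor$. By item 2, there is $x\in S_j$ with $\Lambda_2(z)\subset\Lambda_{R^2}(x)$. Moreover $\Lambda_{R^4}(x)\subset\Lambda\setminus Y$. Lemma 4 at radius $R^2$ gives
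$$1/R\le e^{R^{10}}(2\ell\,\Theta^{-1/2})^{1/R^2}\,\Gamma.$$
This is false, since $\Theta=e^{R^{13}}$. ∎

### Step 4. Removing resonant directions

Let $t^j$ be the random vector $t$ with its coordinates in $S_j$ set to $0$. Passing from $t^j$ to $t^{j+1}$ reveals the couplings in $S_j\setminus S_{j+1}$.

Put $M_j=M(t^j)$ and $Q_j=Q_j(t^j)$. Let $n_j^\pm$ be the largest dimension of a subspace on which $\pm M_j-\Gamma^3Q_j$ is positive definite. Put $n_j=n_j^++n_j^-\le n$.

**Lemma 7.** The numbers $n_j^\pm$ are nondecreasing in $j$. If $j<J$ and $n_j<n$, then $\mathbb P(n_{j+1}>n_j\mid t^j)\ge1/\ell$.

*Proof.* Fix $t^j$. Give $X$ the inner product defined by $Q_j$, with norm $|\cdot|_*$. In this proof, eigenvalues and eigenvectors of forms refer to this inner product.

By Lemma 6(a) and (c), every possible value $t$ of $t^{j+1}$ satisfies
$$|M(t)-M_j|_*\le\Gamma,\qquad\Gamma^3Q_{j+1}(t)\le\varepsilon'Q_j,\qquad\text{where }\varepsilon'=2\varepsilon\Gamma^4.$$
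So $\pm M(t)$ has at least $n_j^\pm$ eigenvalues above $\Gamma^3-\Gamma$. Also, $n_{j+1}^\pm$ is at least the number of eigenvalues of $\pm M(t)$ above $\varepsilon'$. This proves monotonicity.

*Choice of a site.* Suppose $n_j<n$. Take an eigenvector $v$ of $M_j$ with $|v|_*=1$ and eigenvalue $\mu\in[-\Gamma^3,\Gamma^3]$. In the original inner product, $M_jv=\mu Q_jv$, so $\|M_jv\|^2\le\Gamma^7$. By Lemma 6(d),
$$\Theta^{-2}\varepsilon^j\|v\|^2\le\Theta^{-1}(1+\Gamma^7)\le\tfrac12.$$
Hence $\sum_{x\in S_j}K_x(t^j)[v]\ge\frac12$. Choose $x\in S_j$ such that $K=K_x(t^j)$ satisfies $K[v]\ge1/\Gamma$. Note that $0\le K\le Q_j$. By Lemma 6(c), $x\notin S_{j+1}$. The choice of $x$ depends only on $t^j$.

*Effect of this site.* Call a value $t$ of $t^{j+1}$ *stuck* if it gives $n_{j+1}=n_j$. For stuck $t$, the middle $n-n_j$ eigenvalues of $M(t)$ lie in $[-\varepsilon',\varepsilon']$. Weyl's inequality then gives $|\mu|\le2\Gamma$, and so $|M(t)v|_*\le3\Gamma$.

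Let $v_0$ be the projection of $v$ onto the middle spectral subspace of $M(t)$. Then $|v-v_0|_*\le4\Gamma^{-2}$, and hence $K[v_0]\ge1/(2\Gamma)$.

Let $1/\ell\le\sigma\le1-t_x$. Consider $z=cv_0+z_+$, where $z_+$ lies in the span of the top $n_j^+$ eigenvectors of $M(t)$. By Lemma 6(b),
$$
\begin{aligned}
M(t+\sigma e_x)[z]&\ge(\Gamma^3-\Gamma)|z_+|_*^2-\varepsilon'|c|^2+\frac\sigma{2\Gamma}\Big(\frac{|c|^2}{4\Gamma}-|z_+|_*^2\Big)-\varepsilon|z|_*^2\\
&\ge\Gamma^{-3}|z|_*^2.
\end{aligned}
$$
These vectors form a space of dimension $n_j^++1$, and $\Gamma^{-3}>\varepsilon'$. So $t+\sigma e_x$ is not stuck.

Consequently, when the other coordinates are fixed, the stuck values of $t_x$ lie in an interval of length $1/\ell\le1/N$. By (H1), their probability is at most $1-1/N\le1-1/\ell$. ∎

*End of the proof of Proposition 5.* Split the $J-1$ steps into $\ell^{5d+4}\ge n$ blocks of length $\ell^3$. By Lemma 7, the probability that a given block starts with $n_j<n$ and produces no increase is at most $e^{-\ell^2}$. Thus $n_J=n$ outside an event of probability $\mathrm{poly}\cdot e^{-\ell^2}$.

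If $n_J=n$, Lemma 6(a) shows that every eigenvalue of $Q_J^{-1/2}M(t)Q_J^{-1/2}$ has modulus at least $\Gamma^3-\Gamma\ge1$. So $\|M(t)^{-1}\|\le e^{3R^{13}}$. By (8), $\Lambda_L$ is $(E,e^{-R^{14}})$-nonresonant. The total failure probability is $\mathrm{poly}\cdot e^{-\ell^2}\le e^{-3\ell}$. ∎

## 4. Proof of Theorem 3

**Lemma 8.** Let $L$ be a large integer and $L^{-1/4}/2\le m\le1$. Suppose that $\Lambda_{L^2}(x)$ is $(E,e^{-3\sqrt L})$-nonresonant, that $|V|\le L$ on it, and that its $(L,m,E)$-singular points are covered by at most $L^{1/4}$ cubes of radius $3L$. Then $x$ is $(L^2,m-L^{-1/3},E)$-regular.

*Proof.* Put $f=\|(H-E)\psi\|_{x,L^2}$. Call an integer $1\le r\le L^2-L-2$ *good* if all lattice points $y$ with $r-1\le|y-x|\le r+2$ are regular. At most $7L^{5/4}$ integers in this range are not good.

For good $r$, cut off $\psi$ between radii $r$ and $r+1$. Nonresonance, (2) and (5) give
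$$\|\psi\|_{x,r}\le e^{4\sqrt L-mL}\|\psi\|_{x,r+L+2}+e^{5\sqrt L}f.$$
For other $r$, use $\|\psi\|_{x,r}\le\|\psi\|_{x,r+1}$. Starting from $r=1$, we make at least $L-8L^{1/4}$ good steps. Hence
$$\|\psi\|_{x,1}\le e^{-(mL-4\sqrt L)(L-8L^{1/4})}\|\psi\|_{x,L^2}+Le^{5\sqrt L}f,$$
which implies the claim. ∎

Put $L_k=N^{2^k}$. Let $m_k=N^{-1/4}$ for $k\le k_0$, and $m_{k+1}=m_k-L_k^{-1/3}$ for $k\ge k_0$. Then $m_k\ge m_\infty:=N^{-1/4}/2$. The terms $k$-regular, $k$-singular and $k$-free refer to $(L_k,m_k,E)$. Define
$$p_k=\sup_{E\in I}\mathbb P(0\text{ is }k\text{-singular}),\qquad f_k=\sup_{E\in I}\mathbb P(0\text{ is not }k\text{-free}),$$
$$p_k'=\sup_{|x-y|\ge3L_k}\mathbb P(\exists E\in I:\ x\text{ and }y\text{ are both }k\text{-singular}).$$
We prove by induction that
$$
p_k,\,p_k'\le L_k^{-2dA},\qquad f_k\le\sum_{i\le k}L_i^{-2}\le1/N. \tag{10}
$$

### Initial scales

With probability at least $1-2N^{-dA^2}$, the event in (H2) holds and $|V|\le CN^{1/10}$ on $\Lambda_{N^A}$ for all $t_0$. Work on this event, with $k\le k_0$ and $|y|\le2L_k$. We use the Combes–Thomas argument.

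Let $\theta$ equal $1$ on $\Lambda_{L_k-3}(y)$ and vanish outside $\Lambda_{L_k-2}(y)$. Put $\mu=2N^{-1/4}$ and $\varphi=e^{-\mu\langle\cdot-y\rangle}\theta\psi$, where $\langle x\rangle=(1+\sum x_i^2)^{1/2}$. Then
$$\|(H-E)\varphi-e^{-\mu\langle\cdot-y\rangle}(H-E)\theta\psi\|\le C\mu(\|H_0\varphi\|+\|\varphi\|)\le C\mu N^{1/5}\|(H-E)\varphi\|.$$
The right side can be absorbed. Nonresonance and (2) then give
$$\|\psi\|_{y,1}\le CN\big(\|(H-E)\psi\|_{y,L_k}+e^{-\mu(L_k-3)}\|\psi\|_{y,L_k}\big).$$
So $0$ is $k$-free for all $E\in I$ simultaneously. Since $L_{k_0}^{-2dA}=N^{-dA^2/2}$, this proves (10) for $k\le k_0$.

### Induction step

Let $k\ge k_0$, $L=L_k$ and $\ell=L_{k-k_0}$. Then $\ell^A=L^4$ and $\ell^b\le\sqrt L$. By Proposition 5, for each $E\in I$,
$$
\mathbb P\big(\Lambda_{4L^2}\text{ is not }(E,e^{-\sqrt L})\text{-nonresonant}\big)\le e^{-3\ell}. \tag{11}
$$

Outside an event of probability $e^{-3\ell}$, we have $\|w_i\|_\infty+\|u_i\|_\infty\le\sqrt L$ for all $i\in\Lambda_{5L^2}$.

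Consider also the event that, for some $E\in I$, the cube $\Lambda_{4L^2}$ contains $2\ell$ points that are $k$-singular and have mutual distances at least $3L$. Grouping the points into independent pairs bounds its probability by $((8L^2)^{2d}p_k')^\ell\le e^{-3\ell}$.

Outside these last two events, every hypothesis of Lemma 8 except nonresonance holds throughout $\Lambda_{4L^2}$, for all $E\in I$. With (11), this gives $p_{k+1}\le3e^{-3\ell}$.

*Freeness.* Suppose in addition that $0$ is $k$-free and that the cube in (11) is nonresonant. Let $H'$ be obtained by changing $t_0$ within $[0,1]$. The $k$-singular set is unchanged. By (5) for $H'$ near the origin,
$$\|(H-H')\psi\|\le CL\big(e^{-m_kL}\|\psi\|+e^{\sqrt L}\|(H'-E)\psi\|\big).$$
Hence $\Lambda_{4L^2}$ is $(E,e^{-3\sqrt L})$-nonresonant for $H'$. By Lemma 8, $0$ is $(k+1)$-free. So $f_{k+1}\le f_k+3e^{-3\ell}$.

*Two cubes.* Let $|x-y|\ge3L^2$, and discard the two energy-independent exceptional events around each of $x$ and $y$. Put $\eta=e^{-3\sqrt L}$. If both points are $(k+1)$-singular at $E\in I$, then Lemma 8 shows that neither $\Lambda_{L^2}(x)$ nor $\Lambda_{L^2}(y)$ is $(E,\eta)$-nonresonant.

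So $H_{0,\Lambda_{L^2}(x)}+V$ has an eigenvalue $\lambda$ within $\eta$ of $E$. Let $E_\lambda$ be the smallest of the points of $I$ nearest to $\lambda$. Then $\Lambda_{L^2}(y)$ is not $(E_\lambda,3\eta)$-nonresonant. By (3) there are at most poly relevant eigenvalues, and they are independent of the potential in $\Lambda_{L^2}(y)$. So (11) gives
$$
p_{k+1}'\le\mathrm{poly}\cdot e^{-3\ell}\le e^{-L_{k-k_0}}. \tag{12}
$$
This completes the induction.

### Localization

Let $k>k_0$ and $3L_k\le|x-y|<3L_{k+1}$. Outside an event of probability $p_k'$, we have $I=I_x\cup I_y$, where $I_x$ is the closed set of energies in $I$ at which $x$ is $k$-regular.

Partition $I_x$ into at most $Ce^{m_\infty L_k}$ Borel sets of diameter at most $e^{-m_\infty L_k}$. If $\varphi$ lies in the spectral subspace of one piece, (5) gives $\|\chi_x\varphi\|\le2e^{\sqrt{L_k}-m_\infty L_k}\|\varphi\|$. By Cauchy–Schwarz,
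$$\|\chi_x1_{I_x}(H)\|\le Ce^{\sqrt{L_k}-m_\infty L_k/2}.$$
The same holds for $y$. For $|f|\le1$,
$$\|\chi_xf(H)1_I(H)\chi_y\|\le\|\chi_x1_{I_x}(H)\|+\|\chi_y1_{I_y}(H)\|.$$
On the exceptional event the left side is at most $1$. With (12), this proves (1) for $\zeta=1/(2A)$.

Almost surely, therefore, $\sum_x\sup_t\|\chi_xe^{-itH}1_I(H)\chi_y\|<\infty$ for every $y$. Since $\chi_x(H+i)^{-1}$ is compact, the RAGE theorem gives pure point spectrum in $I$.

By (12) and Borel–Cantelli, the following holds almost surely for every $x$ and all large $k$. If $x$ is $k$-singular at $E\in I$, then every $y$ with $3L_k\le|y-x|\le20L_{k+1}$ is $k$-regular at $E$.

Let $\psi$ be an eigenfunction with eigenvalue $E\in I$, and choose $x$ with $\chi_x\psi\ne0$. By (5), $x$ is $k$-singular at $E$ for all large $k$. For $6L_k\le|y-x|\le6L_{k+1}$, iterate (5) $\lfloor|y-x|/(2L_k)\rfloor$ times, starting at $y$. This gives $\|\chi_y\psi\|\le e^{-m_\infty|y-x|/8}\|\psi\|$ for large $k$. ∎

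## 5. The initial estimates

### Proof of Theorem 1(a)

Choose $\delta_0$ so that $u\ge c>0$ on $\mathsf B(0,2\delta_0)$. Realize the Poisson process by thinning one of twice the density with fair coins.

If the unthinned process has points in $\mathsf B(i,\delta_0)$, let $\xi$ be the one nearest to $i$. Let $t_i$ be its coin, and put $u_i=|\lambda|u(\cdot+i-\xi)$. Otherwise put $u_i=0$ and let $t_i$ be an independent fair coin. All other retained points of the unit cell at $i$ contribute to $w_i$. If $\lambda<0$, replace $t_i$ by $1-t_i$ and $w_i$ by $w_i-u_i$.

This is a model as in Theorem 3, with constants uniform in $|\lambda|\le1$. Take $N=\lceil|\lambda|^{-10}\rceil$. Then (H1) holds for small $|\lambda|$.

Poisson tails are superexponential. So for any fixed $c'>0$ and small $|\lambda|$, with probability at least $1-N^{-dA^2}$ every unit cell meeting $\Lambda_{2N^A}$ contains at most $c'\log(1/|\lambda|)$ unthinned points. For small $c'$, this gives $|V|\le\frac12|\lambda|\log(1/|\lambda|)$ on $\Lambda_{N^A}$, whatever $t_0$ is. Thus (H2) holds, and Theorem 3 applies.

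It remains to show that each $E\in I$ with $E>B$ is in the spectrum. For a finite configuration, put
$$W=|\lambda|\sum_ju(\cdot-\xi_j),\qquad T=\operatorname{sgn}(\lambda)\,W^{1/2}(H_B-E)^{-1}W^{1/2}.$$
The operator $T$ is compact and norm-continuous in the positions $\xi_j$. When the points are far apart, $\|T\|<1$.

There are Landau levels on both sides of $E$, so we can choose $\varphi\in C_c^\infty$ with $\operatorname{sgn}(\lambda)\langle\varphi,(H_B-E)^{-1}\varphi\rangle<0$. Place enough points to make $W$ very large on $\operatorname{supp}\varphi$. Testing with $W^{-1/2}\varphi$ gives $\inf\sigma(T)<-1$.

Moving these points apart, we find a configuration with $-1\in\sigma(T)$. By the Birman–Schwinger principle, $E\in\sigma(H_B+\operatorname{sgn}(\lambda)W)$. Almost surely, arbitrarily accurate translates of this configuration occur inside arbitrarily large, otherwise empty regions. Weyl's criterion gives $E\in\sigma(H)$. A countable dense set of such $E$ finishes the proof. ∎

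### Proof of Theorem 1(b)

By scaling, $a^2H$ is unitarily equivalent to $H_{a^2B}+a^2\sum_i\omega_iu(\cdot-i)$. Write $\omega_i=\omega_-+(\omega_+-\omega_-)t_i$. This is a model as in Theorem 3, with constants uniform in $a\le1$. With $N=\lceil a^{-30}\rceil$, (H1) holds for small $a$.

To check (H2), return to the original units. Replace $\omega_i$ by its mean for $i\notin\Lambda_{2N^A}$. This does not change the potential on the cube in (H2).

Tile the plane by squares of side $a\lceil a^{-1/2}\rceil$. By Hoeffding's inequality, outside an event of probability $CN^{2A}e^{-c/\sqrt a}$, the mean of $V$ on every square is $\bar v+O(a^{1/4})$. This holds uniformly in $\omega_0\in[\omega_-,\omega_+]$.

Apply the $L^1$ Poincaré inequality to $|\psi|^2$ on each square, and use $|\nabla|\psi|^2|\le2|\psi|\,|(-i\nabla-\mathcal A)\psi|$. We obtain
$$
|\langle\psi,(V-\bar v)\psi\rangle|\le Ca^{1/4}\langle\psi,(H_B+1)\psi\rangle. \tag{13}
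$$
For $E'$ within $\delta/2$ of $I$, the operator $(H_B+\bar v-E')(H_B+1)^{-1}$ has a uniformly bounded inverse. So (13) gives $\operatorname{dist}(I,\sigma(H_B+V))\ge\delta/2$ for small $a$. After scaling, this distance is at least $a^2\delta/2\ge N^{-1/10}$. This proves (H2), and Theorem 3 applies. ∎

For any $s\in[\omega_-,\omega_+]$, there is a periodic configuration with values $\omega_\pm$ for which (13) holds with $s\int u$ in place of $\bar v$. The spectra of such configurations lie in the almost sure spectrum. This justifies the remark after Theorem 1.

### Proof of Theorem 2

We treat upper edges. For lower edges, apply the estimates below to $-H$, with $1-t_i$ in place of $t_i$.

Put $\delta=2N^{-1/10}$ and $I=[E_0-\delta/2,E_0+\delta/2]$. To check (H2), set $t_i=0$ outside $\Lambda_{2N^A}$. The resulting operator is
$$H_W=H_{[1]}-W,\qquad W=\sum_i(1-t_i)u(\cdot-i),\qquad0\le W\le U.$$

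Let $E\in(E_0,E_0+g)$ and $T=U^{1/2}(H_{[1]}-E)^{-1}U^{1/2}$. By hypothesis, $1-sT$ is invertible for $0\le s\le1$, so $\sup\sigma(T)<1$. We have $W^{1/2}=\mathcal CU^{1/2}$ for a contraction $\mathcal C$. Hence $T_W=\mathcal CT\mathcal C^*$ also satisfies $\sup\sigma(T_W)<1$. It follows that $E\notin\sigma(H_W)$ and
$$W^{1/2}(H_W-E)^{-1}W^{1/2}=T_W(1-T_W)^{-1}\ge-1.$$

Take $E=E_0+\delta$ with $\delta\le g/2$, and let $F=1_{[E_0-\delta,E_0]}(H_W)$. Then $(H_W-E)^{-1}\le2/g-F/(2\delta)$, and so $\|W^{1/2}F\|^2\le C\delta$. Thus, if $\sigma(H_W)$ meets $(E_0-\delta,E_0+\delta)$, there is a unit vector $\psi$ with
$$
\|W^{1/2}\psi\|+\|(H_{[1]}-E_0)\psi\|\le C\sqrt\delta. \tag{14}
$$
It suffices to exclude (14), for all $t_0$, with probability at least $1-N^{-dA^2}$.

Suppose that, for a fixed large $\rho$, every cube $\Lambda_{\rho-1}(z)$ with $z\in\mathbb Z^d$ contains a site with $t_i=0$. Apply Lemma 4 to $H_{[1]}$ at these sites, sum the squares, and use Hölder's inequality. This gives
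$$
\|\psi\|\le C_\rho\big(\|W^{1/2}\psi\|+\|(H_{[1]}-E_0)\psi\|\big). \tag{15}
$$

**Case (ii).** Let $p=\mathbb P(t_0=1)$ and $N=\lceil2/p\rceil$. Then (H1) holds for small $p$. Fix $\rho$ so that each of the cubes contains at least $q=dA^2+dA+1$ sites other than $0$. The probability that all these sites have $t_i=1$ in some cube is at most $CN^{dA}p^q\le N^{-dA^2}$, for small $p$. Outside this event, (15) contradicts (14).

**Case (i).** Condition (H1) holds for all large $N$. Put
$$\gamma=\delta^{1/4},\qquad\Pi=1_{[E_0-\gamma,E_0+\gamma]}(H_{[1]}),\qquad X_i=\Pi u(\cdot-i)\Pi.$$
Inequality (15) with $W=U$ gives $\sum_iX_i\ge c\Pi$ for large $N$.

We claim that $\operatorname{tr}X_i\le C\gamma^\kappa$ for some $\kappa>0$. Use the Bloch–Floquet decomposition, magnetic if necessary. Locally in the quasimomentum $\vartheta$, the eigenvalues near $E_0$ are those of a real-analytic Hermitian matrix $\mathsf h(\vartheta)$. The function $\det(\mathsf h(\vartheta)-E_0)$ is not identically zero, because $E_0$ is not an eigenvalue of $H_{[1]}$. On a compact set, a nonzero real-analytic function has modulus at most $\gamma$ on a set of measure $O(\gamma^\kappa)$. A finite cover of the Brillouin zone therefore bounds the trace of $\Pi$ per unit volume by $C\gamma^\kappa$. This proves the claim.

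It follows that $\sum_iX_i^2\le C\gamma^\kappa$. Let $\Xi=\sum_{i\in\Lambda_{2N^A}}(t_i-\mathbb Et_0)X_i$. The noncommutative Khintchine inequality [LP] states that $\mathbb E\operatorname{tr}(\sum\pm X_i)^{2q}\le C_q\operatorname{tr}(\sum X_i^2)^q$ for self-adjoint $X_i$, independent signs and integers $q\ge1$. After symmetrization it gives
$$\mathbb E\|\Xi\|^{2q}\le C_qN^{dA}\gamma^{\kappa q}.$$

Fix $q$ large and apply Markov's inequality. Changing $t_0$ changes $\Xi$ by $O(\gamma^\kappa)$. So for large $N$, with probability at least $1-N^{-dA^2}$ and for all $t_0$,
$$\Pi W\Pi\ge\big(c(1-\mathbb Et_0)-\|\Xi\|\big)\Pi\ge c'\Pi,$$
where $c'>0$ does not depend on $N$.

A unit vector satisfying (14) has $\|(1-\Pi)\psi\|\le C\delta^{1/4}$. Hence $\|W^{1/2}\psi\|\ge\sqrt{c'}-C\delta^{1/4}$, which contradicts (14) for large $N$.

So (H2) holds in both cases, and Theorem 3 applies. ∎
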